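\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Af}{\mathbb A_{\mathrm f}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\co}{\mathcal O}
\newcommand{\ho}{\widehat{\mathcal O}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gf}{\mathfrak f}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\gA}{\mathfrak A}
\newcommand{\gB}{\mathfrak B}
\newcommand{\bq}{\mathbf q}
\newcommand{\bl}{\mathbf l}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{\mathrm f}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\cl}{Cl}
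\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title[Cubic extensions of number fields of arbitrary degree]
{Distributions of discriminants of cubic extensions of number fields of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the cubic extensions of an arbitrary number field $k$ with a sharp cutoff. We first order them by the smallest house of the discriminant of a basis of integers. Suitably normalized, this agrees with the norm of the relative discriminant up to a bounded factor. For this ordering we establish the secondary term of order $X^{5/6}$ predicted by Datskovsky and Wright, over every $k$ and in every Steinitz class. The error term is $O(X^{4/5+\eps})$, and $O(X^{2/3+\eps})$ if $k$ is totally real. For the ordering by the norm itself, we raise the power saving in the error term from the order $n^{-1}$ to the order $n^{-2/3}$, where $n=[k:\Q]$.
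\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k$ of degree $n$, with ring of integers $\co$, absolute discriminant $\Delta_k$, class number $h_k$, and $r_1$ real and $r_2$ complex places. Let $\rho_k$ be the residue of $\zeta_k(s)$ at $s=1$. The {\em house} $\|a\|$ of $a\in k$ is the largest absolute value of its conjugates.

The discriminant of a cubic extension $F/k$ can be measured as an ideal, by the norm $N(\Delta_{F/k})$, or as a number, by
\[
H(F):=\min\|\disc(e_1,e_2,e_3)\|^n.
\]
Here the minimum is over the $k$-bases of $F$ that consist of algebraic integers. For $k=\Q$ both measures equal $|\Delta_F|$, and in general
\[
N(\Delta_{F/k})\le H(F)\le\Delta_kN(\Delta_{F/k}).
\]

We call the isomorphism class $j$ of the $k\otimes\R$-algebra $F\otimes\R$ the {\em type} of $F$, and write $r(j)$ for the number of real places of $k$ that split completely. For $\ga\in\cl(k)$, let $\cF(j,\ga)$ be the set of isomorphism classes of cubic field extensions of $k$ of type $j$ and Steinitz class $\ga$. We put
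\[
\gA_j=\frac{\rho_k}{2^{r_1+r_2+1}3^{r(j)+r_2}},\qquad
\gB_j=\frac{3^{r_1+(r_2-r(j))/2}\rho_k}{5\cdot2^{r_1+r_2}\Delta_k^{1/2}}
\left(\frac{\Gamma(1/3)^3}{2\pi}\right)^{n},
\]
\[
A_j=\frac{\gA_j}{h_k\zeta_k(3)},\qquad
B_j(\ga)=\frac{\gB_j}{h_k\zeta_k(2)}
\sum_{\omega^3=1}\omega(\ga)^{-1}\frac{L(1/3,\omega^{-1})}{L(5/3,\omega)},
\]
where $\omega$ runs over characters of $\cl(k)$. Finally $\kappa_\ga(s)>0$ denotes the mean value of $(N/H)^s$ on a component of the Arakelov class group (Definition \ref{defn:P}).

\begin{thm}[Theorem \ref{thm:house}]\label{thm:introhouse}
Let $k$ be any number field. Put $\theta=2/3$ if $k$ is totally real and $\theta=4/5$ otherwise. For any $\eps>0$,
\[
\#\{F\in\cF(j,\ga)\mid H(F)\le X\}
=\kappa_\ga(1)A_jX+\kappa_\ga(5/6)B_j(\ga)X^{5/6}+O(X^{\theta+\eps}).
\]
\end{thm}

Every field is counted once, without smoothing, and the exponent $\theta$ does not depend on the degree. For $k=\Q$ this is the theorem of Bhargava, Taniguchi and Thorne \cite{BTT}. If $k$ is imaginary quadratic then $H/N$ is constant on each Steinitz class, so the theorem also applies to the ordering by the norm. The coefficient $B_j(\ga)$ depends only on $\ga$ modulo cubes. It varies with $\ga$ precisely when $L(1/3,\omega)\ne0$ for some class character $\omega$ of order three.

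Our second theorem concerns the ordering by the norm over an arbitrary $k$.

\begin{thm}[Theorem \ref{thm:norm}]\label{thm:intronorm}
Let $k$ be any number field of degree $n$. Then
\[
\#\{F\in\cF(j,\ga)\mid N(\Delta_{F/k})\le X\}
=A_jX+O\bigl(X^{1-n^{-2/3}/120}\bigr).
\]
\end{thm}

The point is the order $n^{-2/3}$ of the saving. Landau's method and the geometry of numbers save $O(1/n)$. The constant $120$ is not optimized, and the gain is numerical only for very large $n$. We do not prove that the secondary term is present in the sharp count by the norm for every $k$. That form of the conjecture remains open.

\medskip

We now recall earlier work. The main term is due to Davenport and Heilbronn \cite{DH} over $\Q$ and to Datskovsky and Wright \cite{DW2} over $k$. Kable and Wright \cite{KW} showed that it is shared equally among the Steinitz classes. The exponent $5/6$ comes from a pole of Shintani's zeta function \cite{Sh}, whose adelic theory was developed in \cite{Wr,DW1}. The secondary term for fields was conjectured in \cite{DW2,Ro}. Over $\Q$ it was proved by Bhargava, Shankar and Tsimerman \cite{BST} and by Taniguchi and Thorne \cite{TT1}. The error term over $\Q$ was lowered to $O(X^{2/3+\eps})$ in \cite{BTT}, and slightly further by Ahlquist \cite{Ah}.

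Our starting point is Taniguchi's paper \cite{Ta}, which counts cubic orders over $\co$. He obtained the secondary term for quadratic $k$, with error $O(X^{9/11+\eps})$. For $n\ge3$ his error term is $O(X^{1-2/(5n+1)+\eps})$, which hides the secondary term. A secondary term for field extensions of quadratic fields is announced in \cite{Th}. We know of no sharp count with a secondary term in the literature for $n\ge3$.

The obstacle is that the zeta function has $4n$ gamma factors. For Hecke $L$-functions the analogous obstacle can now be avoided by using a zero-free half-plane (see \cite{Li}). That argument needs an Euler product, which Shintani's zeta function lacks. We use no result on zeros.

\medskip

For Theorem \ref{thm:introhouse} we regard the discriminant as a point of the Arakelov class group and use all unramified Hecke characters, including those of infinite order. The condition $H\le X$ says that a box contains a non-zero lattice point. Inclusion--exclusion and Minkowski's theorem reduce it to finitely many boxes modulo units. A box can be approximated with error about $1/T$ using frequencies whose {\em product} over the infinite places is at most $T$. So the conductors that occur are bounded by a power of $T$ that does not depend on $n$. The approximation is Smolyak's hyperbolic cross \cite{Sm}, and the same phenomenon underlies the small discrepancy of algebraic lattices in boxes \cite{Sk}. The cancellation in the inclusion--exclusion is familiar from the Scarf and hull complexes of a lattice \cite{BS}.

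For Theorem \ref{thm:intronorm} we use the method of Vinogradov and Korobov (see \cite[\S8.5]{IK}, and \cite{Mi} for Hecke $L$-functions), with Wooley's mean value theorem over $k$ \cite{Wo}. We shift a cubic form by multiples of the cube of a short linear form. Such a shift is available everywhere in the fundamental domain, so the cusps need no separate treatment. In both proofs we pass from orders to fields by the discriminant-reducing identity of \cite{BST}, which was combined with zeta functions in \cite{BTT}.

Section \ref{sec:alg} contains the algebraic preparation. In Section \ref{sec:zeta} we bound the Dirichlet series uniformly in all parameters. Section \ref{sec:tauber} proves a Tauberian theorem for $H$, and Section \ref{sec:exp} treats the exponential sums. The density theorems follow in Section \ref{sec:density}.

\bigskip
\noindent{\bf Notation.}
We put $r=r_1+r_2$, $k_\infty=k\otimes\R$ and $\R_+=(0,\infty)$. The adeles and finite adeles are $\A$ and $\Af$, and $\ho$ is the closure of $\co$ in $\Af$. For $v\mid\infty$ let $n_v=[k_v:\R]$. For $a=(a_v)\in k_\infty$ let $|a|_\infty=\prod|a_v|^{n_v}$ and $\|a\|=\max|a_v|$, where $|\cdot|$ is the ordinary absolute value. The normalized absolute value at a place $v$ is $|\cdot|_v$, and $|\cdot|$ also denotes the norm of an idele. The norms of ideals $\gp,\gq,\gf$ are written $p,q,f$. We write $\sigma=\Re(s)$ and $e(x)=e^{2\pi ix}$. Implied constants may depend on $k$, $\eps$ and fixed test functions.

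\section{Cubic algebras and their discriminants}\label{sec:alg}

\subsection{The group of discriminants}
We index the coordinates of $\R_+^r$ by the infinite places. For $a\in k^\times$ let $[a]=(|a_v|^2)_v\in\R_+^r$, and let $U=\{[a]\mid a\in\co^\times\}$.

\begin{defn}\label{defn:P}
Let $\cP$ be the group of pairs $(\ga,y)$, with $\ga$ a fractional ideal and $y\in\R_+^r$, modulo the pairs $(a^{-1}\co,[a])$ for $a\in k^\times$. We define functions on $\cP$ by
\[
N(\ga,y)=N(\ga)^2\prod_vy_v^{n_v},\qquad
H(\ga,y)=\min_{0\ne a\in\ga}\ \max_v\,(|a_v|^2y_v)^n.
\]
Let $\cP_\ga\cong\R_+^r/U$ be the component consisting of the classes of the pairs $(\ga,y)$, and let $\cP^1$ be the kernel of $N$, a compact group. We denote by $\kappa_\ga(s)$ the mean value of $H^{-s}$ on $\cP_\ga\cap\cP^1$.
\end{defn}

The product formula and Minkowski's theorem give $N\le H\le\Delta_kN$. The map $\lambda\mapsto(\co,(\lambda^{1/n})_v)$ gives a decomposition $\cP=\R_+\times\cP^1$, and both $N$ and $H$ are homogeneous of degree one in $\lambda$. Let $dD$ be the product of $d\lambda/\lambda$ and the invariant probability measure on $\cP^1$.

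Let $\Omega$ be the group of characters of $\cP$ trivial on $\R_+$. It contains the group $\cl(k)^*$ of class characters. For $\omega\in\Omega$ we write $\omega(\ga)=\omega(\ga,1)$ and define real numbers $\tau_v$ and the conductor $C(s,\omega)$ by
\[
\omega(\co,y)=\prod_vy_v^{-in_v\tau_v},\qquad
C(s,\omega)=\prod_{v\mid\infty}(1+|s+i\tau_v|)^{n_v}.
\]
The vectors $(\tau_v)$ form a lattice in the hyperplane $\sum n_v\tau_v=0$, and each comes from $h_k$ characters. We put $\delta(\omega)=1$ if $\omega$ is trivial and $\delta(\omega)=0$ otherwise. An idele $c$ determines the element $(\mathfrak c,(|c_v|^{-2})_v)$ of $\cP$, where $\mathfrak c$ is the ideal of $c$. In this way we regard the elements of $\Omega$ as unramified idele class characters.

By a {\em cubic algebra} we mean an $\co$-order $R$ in a separable cubic $k$-algebra $F$.

\begin{defn}
Choose a $k$-basis $e_1,e_2,e_3$ of $F$ and write $\bigwedge^3R=\ga\cdot e_1\wedge e_2\wedge e_3$. We put
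\[
D(R)=\bigl(\ga,(|\disc(e_1,e_2,e_3)_v|)_v\bigr)\in\cP,\qquad D(F)=D(\co_F).
\]
\end{defn}

This does not depend on the basis. The component of $D(R)$ is the Steinitz class of $R$, and $N(D(R))=N(\Delta_{R/\co})$. If $R$ has index ideal $\gf$ in $\co_F$, then $D(R)=D(F)\cdot(\gf,1)$. As $\co_F\cong\co^2\oplus\ga$, each element of $\bigwedge^3\co_F$ is a wedge of three integers. Hence $H(D(F))=H(F)$.

\subsection{Parameterization}
Let $V$ be the space of forms $x=x_0v_1^3+x_1v_1^2v_2+x_2v_1v_2^2+x_3v_2^3$. The group $G=\mathrm{GL}(2)$ acts by $(gx)(v)=(\det g)^{-1}x(vg)$. The discriminant
\[
P(x)=x_1^2x_2^2-4x_0x_2^3-4x_1^3x_3+18x_0x_1x_2x_3-27x_0^2x_3^2
\]
satisfies $P(gx)=(\det g)^2P(x)$. The open $G_{k_\infty}$-orbits $V_j\subset V_{k_\infty}$ are indexed by the types $j$.

We use the Delone--Faddeev correspondence over $\co$ \cite[\S3]{Ta} in the following form. The $G_k$-orbits of forms $x\in V_k$ with $P(x)\ne0$ correspond to the separable cubic algebras $F$, and the stabilizer of $x$ is $\aut(F)$. The form $x$ is the index form on $F/k\cong k^2$. An order $R\subset F$ consists of the integral elements whose image lies in the lattice $R/\co$. For $g\in G_{\Af}$, the lattice $k^2\cap\ho^2g$ comes from an order $R$ if and only if $gx\in V_{\ho}$. In that case $D(R)$ equals
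\[
D(g,x):=\bigl((\det g),(|P(x)_v|)_v\bigr).
\]
Thus a $G_{\ho}$-invariant function $\phi$ supported on $V_{\ho}$ may be evaluated at cubic algebras.

Give $G_{\ho}$ volume one. Let $\Psi$ be bounded with compact support in $V_j$, and let $W$ be bounded with compact support in $\cP$, both measurable. Unfolding gives
\begin{multline}\label{eq:unfold}
\int_{G_\A/G_k}\sum_{x\in V_k\cap V_j}\Psi(g_\infty x)\phi(g_\fin x)W(D(g_\fin,x))\,dg\\
=\int_{G_{k_\infty}}\Psi(gy)\,dg\cdot\sum_{R\text{ of type }j}\frac{\phi(R)W(D(R))}{\#\aut(R)},
\end{multline}
where $y\in V_j$ is arbitrary and $R$ runs over isomorphism classes.

\subsection{Reduction to maximal orders}
For $x\in V_{\co_\gp}$ let $\eta_\gp(x)$ be the number of zeros of $x$ in $\mathbb P^1(\co/\gp)$, and let $\eta_\gp^*(x)$ be the number of zeros of multiplicity at least three. Both equal $p+1$ if $x\equiv0$ mod $\gp$. Otherwise we call $x$ {\em primitive}. For squarefree $\gq$ we put $\eta_\gq=\prod_{\gp\mid\gq}\eta_\gp$ and $\eta^*_\gq=\prod_{\gp\mid\gq}\eta^*_\gp$ on $V_{\ho}$, and extend these functions by zero to $V_{\Af}$.

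\begin{defn}\label{defn:mu}
Let $\bq=(\gq_1,\gq_2,\gq_3)$ denote a triple of integral ideals with squarefree product. We associate with it $\gq=\gq_1\gq_2$, $\gf=\gq_1\gq_2^2\gq_3^2$, and the value $\mathrm{sgn}(\bq)$ of the M\"obius function at $\gq_1\gq_3$. We define positive measures on $\cP$ by
\[
\mu_\bq(W)=\sum_{R\text{ of type }j}\frac{\eta_\gq(R)\,W(D(R)\cdot(\gf,1))}{\#\aut(R)},\qquad
\mu^{\max}(W)=\sum_{F\text{ of type }j}\frac{W(D(F))}{\#\aut(F)}.
\]
Here $F$ runs over all separable cubic algebras.
\end{defn}

The next identity is due to Bhargava, Shankar and Tsimerman \cite{BST} for $\co=\mathbb Z$. We include the proof for $\co$.

\begin{prop}\label{prop:sieve}
We have $\mu^{\max}=\sum_\bq\mathrm{sgn}(\bq)\mu_\bq$. The sum is finite on each set $\{N\le X\}$.
\end{prop}

\begin{proof}
Fix $F$ and $\gp$, with uniformizer $\pi$. Let $R$ run over the $\co_\gp$-orders of $F\otimes k_\gp$, and let $l(R)$ be the colength of $R$ in the maximal order. Put $Z=\sum z^{l(R)}$ and $Z'=\sum\eta_\gp(R)z^{l(R)}$. It suffices to prove
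\begin{equation}\label{eq:local}
1=Z-zZ'+z^2Z'-z^2Z,
\end{equation}
since we may then multiply over $\gp$ and sum over $F$.

Let $x$ be the form of $R$. The sublattices of $R/\co_\gp$ of colength one are indexed by $\mathbb P^1(\co/\gp)$, and so are the overlattices. Those indexed by $(1:0)$ have the forms
\[
(x_0/\pi,x_1,\pi x_2,\pi^2x_3)\quad\text{and}\quad(x_0/\pi^2,x_1/\pi,x_2,\pi x_3).
\]
So $R$ has $\eta_\gp(R)$ suborders of colength one. Hence $zZ'=\sum\nu(R)z^{l(R)}$, where $\nu(R)$ is the number of orders containing $R$ with colength one.

If $R$ is maximal, then $x$ is primitive and $\nu(R)=0$. If $x=\pi x''$ with $x''$ integral, then $\nu(R)=\eta_\gp(x'')$. These orders contribute $z^2Z'$ to $zZ'$ and $z^2Z$ to $Z$. Now let $x$ be primitive and $R$ not maximal. An overorder gives a multiple zero of $x$, so $\nu(R)\le1$. In suitable bases
\[
x=(\pi^{2a-b}x_0',\pi^ax_1',\pi^bx_2',\pi^{2b-a}x_3'),\qquad a>b\ge0,
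\]
where $x'$ is the form of the maximal order. Thus $\nu(R)=1$. We conclude that $zZ'=z^2Z'+(Z-z^2Z-1)$, which is \eqref{eq:local}.
\end{proof}

\section{The Dirichlet series}\label{sec:zeta}

\subsection{The Dirichlet series for binary cubic forms}

\begin{defn}
For a $G_{\ho}$-invariant Schwartz--Bruhat function $\phi$ on $V_{\Af}$ and $\omega\in\Omega$, we put
\[
\xi_j(\phi;s,\omega)=\sum_{x\in G_k\backslash(V_k\cap V_j)}\frac1{\#\mathrm{Stab}(G_k;x)}
\sum_{g\in G_{\ho}\backslash G_{\Af}}\phi(gx)\frac{\omega(D(g,x))}{N(D(g,x))^s}.
\]
Let $\widehat\phi$ be the Fourier transform of $\phi$ for the standard additive character and the pairing $x_0y_3-\frac13x_1y_2+\frac13x_2y_1-x_3y_0$.
\end{defn}

If $\phi$ is supported on $V_{\ho}$, the series is $\sum_R\phi(R)\omega(D(R))N(\Delta_{R/\co})^{-s}/\#\aut(R)$. In general, Wright's zeta function
\[
\int_{G_\A/G_k}|\det g|^{2s}\omega(\det g)\sum_{x\in V_k,\,P(x)\ne0}\Phi(gx)\,dg,\qquad
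\Phi=\phi\otimes\bigotimes_{v\mid\infty}\Phi_v,
\]
unfolds to the sum over $j$ of $\xi_j(\phi;s,\omega)$ times the local zeta functions of the $\Phi_v$ at the points $s+i\tau_v$. The global theory \cite{Wr} and the local theory \cite{DW1} therefore give the following. See also \cite[\S\S7.1, 8]{Ta} for the constants.

\begin{thm}[Wright, Datskovsky--Wright]\label{thm:DW}
\begin{enumerate}[{\rm (1)}]
\item The series $\xi_j(\phi;s,\omega)$ converges absolutely for $\sigma>1$. Its product with $(s-1)(s-5/6)$ is entire of finite order.
\item We have
\[
\xi_j(\phi;1-s,\omega)=\sum_{j'}\Bigl(\prod_{v\mid\infty}\Gamma_{v,j,j'}(s-i\tau_v)\Bigr)\xi_{j'}(\widehat\phi;s,\omega^{-1}).
\]
Here $\Gamma_{v,j,j'}(s)$ is independent of $\phi$ and $\omega$. It is $(\Gamma(s)^2\Gamma(s-\frac16)\Gamma(s+\frac16))^{n_v}$ times an entire function that is $O(e^{2\pi n_v|\Im s|})$ in vertical strips.
\item Let $\phi=\prod\phi_\gp$ be supported on $V_{\ho}$. The residues at $s=1$ and $s=5/6$ are
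\[
\delta(\omega)\zeta_k(2)\Bigl(\gA_j\prod_\gp\mathcal A(\phi_\gp)+\frac{\rho_k}{2^{r+1}}\prod_\gp\mathcal B(\phi_\gp)\Bigr),\qquad
\frac56\,\delta(\omega^3)\gB_jL(1/3,\omega^{-1})\prod_\gp\mathcal C(\phi_\gp).
\]
Here $\mathcal A,\mathcal B,\mathcal C$ denote integration over $V_{\co_\gp}$ against the following measures, each scaled to have total mass one: $dx$; $|x_1|_\gp\,dx_1dx_2dx_3$ on $x_0=0$; and $\omega(x_0)^{-1}|x_0|_\gp^{-2/3}dx$.
\end{enumerate}
\end{thm}

In particular, poles occur only for $\omega\in\cl(k)^*$.

\begin{rem}
The residue at $5/6$ is a Tate integral in $x_0$ at the point $1/3$. Its character is determined by homogeneity. Replacing $\Phi(x)$ by $\Phi(cx)$ multiplies the residue by $|c|^{-10/3}\omega(c)^{-2}$, so the character is $\omega^2=\omega^{-1}$. This agrees with \cite{TT2} for $k=\Q$. In \cite{Ta} the value $\zeta_k(1/3)$ is written for every cubic $\omega$, and the secondary constant of \cite[Theorem 1.2]{Ta} should be adjusted accordingly when $3\mid h_k$.
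\end{rem}

\subsection{A uniform bound}

\begin{lem}\label{lem:abs}
For fixed $\sigma>1$ we have $\xi_j(\eta_\gq;\sigma,1)\ll q^\eps$ and $\xi_j(\eta^*_\gq;\sigma,1)\ll q^{-2+\eps}$.
\end{lem}

\begin{proof}
We sum first over the orders of a given $F$. By \cite[Theorem 6.1]{DW1}, their generating series by index is $\zeta_k(2s)\zeta_k(3s-1)\zeta_F(s)/\zeta_F(2s)$. At $s=2\sigma$ its Euler factors are $1+O(p^{-2})$, uniformly in $F$, and the imprimitive forms contribute $O(p^{-4})$. With the weight $\eta_\gp$ the Euler factor is therefore $O(1)$. This gives the first bound.

With the weight $\eta^*_\gp$ the factor is $1+O(p^{-2})$ if $\gp$ is totally ramified in $F$, and $O(p^{-2})$ if not. So it is enough to know that
\[
\sum_{F\text{ totally ramified at every }\gp\mid\gq'}N(\Delta_{F/k})^{-\sigma}\ll N(\gq')^{-2+\eps}
\]
for squarefree $\gq'$. For non-cyclic fields this is the uniformity estimate of \cite[\S6]{DW2}. For cyclic fields it follows from class field theory: there are $O(N(\mathfrak c)^\eps)$ of conductor $\mathfrak c$, and they have discriminant $\mathfrak c^2$.
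\end{proof}

\begin{prop}\label{prop:convex}
For $\sigma\ge0$ and $s$ at distance at least $\eps$ from $1$ and $5/6$,
\[
\xi_j(\eta_\gq;s,\omega)\ll\bigl(qC(s,\omega)^2\bigr)^{\max(1-\sigma,0)+\eps},
\]
uniformly in squarefree $\gq$ and $\omega\in\Omega$.
\end{prop}

\begin{proof}
The function $\eta_\gp$ is the sum of the characteristic functions of the $p+1$ translates under $G_{\co_\gp}$ of the lattice $\{x\in V_{\co_\gp}\mid x_0\in\gp\}$. This lattice has index $p$. If $\mathfrak d$ is the different of $k$, its dual is contained in
\[
(\mathfrak d\gp)^{-1}\{y\in V_{\co_\gp}\mid y_0,y_1,y_2\in\gp\}.
\]
Hence $|\widehat\eta_\gq(y)|\ll q^{-1}\eta^*_\gq(cy)$, where $c$ is a finite idele generating $\mathfrak d\gq$. Replacing $\phi(y)$ by $\phi(cy)$ multiplies $\xi_j(\phi;s,1)$ by $N(\mathfrak d\gq)^{4s}$. By Lemma \ref{lem:abs}, the series $\xi_{j'}(\widehat\eta_\gq;s,\omega^{-1})$ are thus $O(q^{1+5\eps})$ on $\sigma=1+\eps$. The functional equation and Stirling's formula give
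\[
\xi_j(\eta_\gq;s,\omega)\ll q^{1+5\eps}C(s,\omega)^{2+4\eps}\qquad(\sigma=-\eps).
\]
On $\sigma=1+\eps$ the series is $O(q^\eps)$. We multiply by $(s-1)(s-5/6)/(s+2)^2$ and apply the Phragm\'en--Lindel\"of principle, as in \cite[\S5.2]{IK}.
\end{proof}

For a measure $\mu$ on $\cP$ we write $\xi(\mu;s,\omega)=\int\omega N^{-s}d\mu$. Thus
\begin{equation}\label{eq:xiq}
\xi(\mu_\bq;s,\omega)=\omega(\gf)f^{-2s}\xi_j(\eta_\gq;s,\omega).
\end{equation}
By Lemma \ref{lem:abs} with $\sigma=1+\eps$,
\begin{equation}\label{eq:trivial}
\mu_\bq\{N\le X\}\ll q^\eps(X/f^2)^{1+\eps}.
\end{equation}

\begin{prop}\label{prop:max}
The residue of $\xi(\mu_\bq;s,\omega)$ at $\beta\in\{1,5/6\}$ is $O(q^\eps f^{-2\beta})$. The sums over $\bq$ of these residues, with the signs $\mathrm{sgn}(\bq)$, are
\[
\delta(\omega)\Bigl(\frac{\gA_j}{\zeta_k(3)}+\frac{\rho_k}{2^{r+1}\zeta_k(2)}\Bigr)
\quad\text{and}\quad
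\frac56\,\delta(\omega^3)\frac{\gB_jL(1/3,\omega^{-1})}{\zeta_k(2)L(5/3,\omega)}.
\]
The series $\xi(\mu^{\max};s,\omega)$ continues to $\sigma>2/3$, with at most simple poles at $1$ and $5/6$, having these residues. Away from the poles it is $O(C(s,\omega)^{2\max(1-\sigma,0)+\eps})$ for $\sigma\ge2/3+\eps$.
\end{prop}

\begin{proof}
For each measure in Theorem \ref{thm:DW} (3), the coordinate $x_3$ is uniformly distributed and independent of the others. So each of the $p$ points other than $(1:0)$ is a zero of $x$ on a set of mass $1/p$. The integral of $\eta_\gp$ is therefore $1+u$, where $u$ is the mass of $\{x_0\in\gp\}$. In the three cases
\[
u=p^{-1},\qquad u=1,\qquad u=\omega(\gp)^{-1}p^{-1/3}.
\]
This proves the bound. With $z=\omega(\gp)p^{-2\beta}$, the sum over $\bq$ has the Euler factor
\[
1-z(1+u)+z^2(1+u)-z^2=(1-z)(1-uz),
\]
which gives the two values. The remaining assertions follow from Propositions \ref{prop:sieve} and \ref{prop:convex}, because $\sum_\bq q^{1-\sigma}f^{-2\sigma}$ converges for $\sigma>2/3$.
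\end{proof}

\subsection{Contributions of quadratic algebras}
Let $\mu^{\rm red}$ be the sum of the unit masses at the points $D(k\times E)$, where $E$ runs over the separable quadratic algebras with $k\times E$ of type $j$. Fix a finite set $S$ of places, containing those above $2$ and $\infty$, such that the ring $\co_S$ of $S$-integers is principal. Let $L^S$ denote an $L$-function without its factors in $S$.

\begin{prop}\label{prop:red}
For $\omega\in\Omega$ we have
\[
\xi(\mu^{\rm red};s,\omega)=\sum_\chi c_\chi(s)\frac{L^S(s,\chi)}{L^S(2s,\chi^2)}.
\]
The sum is over $O(1)$ idele class characters of bounded finite conductor with $\chi^2=\omega$. The $c_\chi$ are Dirichlet polynomials with bounded length and coefficients.

Consequently, the only pole in $\sigma>1/2$ is at $s=1$ for $\omega=1$. It is simple, with residue $\rho_k/(2^r\zeta_k(2))$. Away from it, the function is $O(C(s,\omega)^{(1-\sigma)/2+\eps})$ for $1/2+\eps\le\sigma\le1$.
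\end{prop}

\begin{proof}
The algebras $E=k[\sqrt d]$ correspond to the squarefree $d\in\co_S$ modulo $\co_S^{\times2}$. The basis $1,\sqrt d/2$ has discriminant $d$ and is an integral basis outside $S$. For the finite $v\in S$ choose real $\tau_v$ with $\omega_v=|\cdot|_v^{2i\tau_v}$. The term of $E$ in the series is then
\[
\prod_{v\in S}|d|_v^{-s-i\tau_v}\prod_{v\in S,\ v\nmid\infty}|\Delta_{E/k}|_v^{s+i\tau_v}.
\]
The second product and the condition on the type depend only on the class of $d$ in the finite group $\prod_{v\in S}k_v^\times/k_v^{\times2}$. We expand them in the characters $\psi$ of this group.

The character $\psi\prod_{v\in S}|\cdot|_v^{i\tau_v}$ is trivial on $\co_S^{\times2}$. The sum over $d$ vanishes unless it is trivial on $\co_S^\times$. In that case it defines an idele class character $\chi$, unramified outside $S$, with $\chi^2=\omega$. The sum over $d$ is then $[\co_S^\times:\co_S^{\times2}]L^S(s,\chi)/L^S(2s,\chi^2)$.

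The final estimate is the convexity bound for $L(s,\chi)$. The residue is the density of quadratic extensions of a given type, which is computed in \cite[\S4]{DW2}.
\end{proof}

\section{A Tauberian theorem}\label{sec:tauber}

\subsection{Reduction to boxes}
Inequalities between vectors in $\R_+^r$, or between a vector and a number, are meant coordinatewise.

\begin{lem}\label{lem:boxes}
For each $\ga$ there are finitely many $b_i\in\R_+^r$ and integers $c_i$ such that, for all $y\in\R_+^r$ and $X>0$,
\[
\one[H(\ga,y)\le X]=\sum_ic_i\sum_{u\in U}\one[ub_iy\le X^{1/n}].
\]
\end{lem}

\begin{proof}
Let $\mathcal M=\{[a]\mid0\ne a\in\ga\}$. This set is $U$-invariant, and only finitely many of its elements lie below a given vector. The condition $H(\ga,y)\le X$ means that $zy\le X^{1/n}$ for some $z\in\mathcal M$. For a finite non-empty $\mathcal S\subset\mathcal M$, let $\vee\mathcal S$ be its coordinatewise maximum. By inclusion--exclusion,
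\[
\one[H(\ga,y)\le X]=\sum_bc(b)\one[by\le X^{1/n}],\qquad
c(b)=\sum_{\vee\mathcal S=b}(-1)^{\#\mathcal S-1}.
\]
The function $c$ is $U$-invariant. We show that its support is finite modulo $U$.

Suppose that some $z\in\mathcal M$ has $z_v<b_v$ for every $v$. Adding or removing $z$ is then a sign-reversing involution on the sets with $\vee\mathcal S=b$, so $c(b)=0$. By Minkowski's theorem such a $z$ exists if $\prod b_v^{n_v}>\Delta_kN(\ga)^2$. Hence $c(b)\ne0$ implies
\[
N(\ga)^2\le\prod_vb_v^{n_v}\le\Delta_kN(\ga)^2.
\]
By the unit theorem, these $b$ lie in a compact set modulo $U$. A compact set contains only finitely many vectors $\vee\mathcal S$.
\end{proof}

\subsection{Approximation of a box}
Fix a smooth $\varphi\colon\R\to[0,1]$ with $\varphi(w)=1$ for $w\le0$ and $\varphi(w)=0$ for $w\ge1$. Fix also $\gamma\in C_c^\infty(\R)$ with $\gamma\ge\one_{[0,2]}$. We put $\psi_0=\varphi$ and $\gamma_0(w)=\varphi(w-1)$, and for $l\ge1$
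\[
\psi_l(w)=\varphi(2^lw)-\varphi(2^{l-1}w),\qquad\gamma_l(w)=\gamma(2^lw).
\]
For $\bl=(l_1,\dots,l_r)\in\mathbb Z_{\ge0}^r$ let $|\bl|=\sum l_v$. Let $\psi_\bl$ and $\gamma_\bl$ be the corresponding product functions on $\R^r$.

\begin{lem}\label{lem:cross}
Let $\chi_0$ be the characteristic function of $(-\infty,0]^r$. For each integer $J\ge1$,
\[
\Bigl|\chi_0-\sum_{|\bl|<J}\psi_\bl\Bigr|\le\sum_{|\bl|=J}\gamma_\bl.
\]
\end{lem}

\begin{proof}
We have $\sum_{l\ge0}\psi_l=\one_{(-\infty,0]}$, the sum being finite at each point. Moreover $|\psi_l|\le\gamma_l$ and $|\sum_{l'\ge l}\psi_{l'}|\le\gamma_l$ for all $l\ge0$. The difference in the lemma is $\sum_{|\bl|\ge J}\psi_\bl$. Group its terms by the first index $v$ with $l_1+\dots+l_v\ge J$ and by the values $l_1,\dots,l_{v-1}$. The sum over a group is at most $\gamma_{\bl'}$ in absolute value, where
\[
\bl'=(l_1,\dots,l_{v-1},\,J-l_1-\dots-l_{v-1},\,0,\dots,0).
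\]
Since $v$ is the last non-zero position of $\bl'$, different groups give different $\bl'$.
\end{proof}

\subsection{The theorem}
Put $m=\max_vn_v$, so that $\theta=2m/(2m+1)$.

\begin{thm}\label{thm:tauber}
Fix $0<\sigma_0<5/6$ and $\alpha\ge0$. Let $\mu$ be a positive measure on $\cP$ such that $\xi(\mu;s,1)$ converges for $\sigma>1$. Assume the following for all $\omega\in\Omega$.
\begin{enumerate}[{\rm (1)}]
\item The function $\xi(\mu;s,\omega)$ is meromorphic and of polynomial growth in $\sigma\ge\sigma_0$.
\item Its poles there are simple. They occur only at $\beta\in\{1,5/6\}$ and for $\omega\in\cl(k)^*$, with residues $c_{\beta,\omega}$.
\item On $\sigma=\sigma_0$ we have $|\xi(\mu;s,\omega)|\le KC(s,\omega)^\alpha$.
\end{enumerate}
Then for all $X>0$ and $T\ge2$,
\begin{multline*}
\mu\{D\in\cP_\ga\mid H(D)\le X\}
=\frac1{h_k}\sum_{\beta,\omega}\omega(\ga)^{-1}c_{\beta,\omega}\kappa_\ga(\beta)\frac{X^\beta}\beta\\
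+O\Bigl((\log T)^r\Bigl(\frac1T\sum_{\beta,\omega}|c_{\beta,\omega}|X^\beta+KX^{\sigma_0}T^{m\alpha}\Bigr)\Bigr).
\end{multline*}
The implied constant depends only on $k$, $\sigma_0$ and $\alpha$.
\end{thm}

\begin{proof}
Let $\mu_0$ be the measure $\sum_{\beta,\omega}c_{\beta,\omega}N^\beta\omega^{-1}dD$. The main term is the $\mu_0$-measure of the set in question. Let $b$ be one of the vectors of Lemma \ref{lem:boxes}. For a function $\psi$ on $\R^r$, define $W[\psi]$ on $\cP_\ga$ by
\[
W[\psi](\ga,y)=\sum_{u\in U}\psi\bigl(\log(uby/X^{1/n})\bigr),
\]
and extend it by zero to $\cP$. By Lemma \ref{lem:boxes} it suffices to bound $(\mu-\mu_0)(W[\chi_0])$.

Let $W=W[\psi]$, where $\psi$ is $\psi_\bl$ or $\gamma_\bl$, and put $\widetilde W(s,\omega)=\int WN^s\omega^{-1}dD$. Unfolding the sum over $U$ gives
\[
|\widetilde W(s,\omega)|\asymp X^\sigma\Bigl|\int_{\R^r}\psi(w)\prod_ve^{n_v(s+i\tau_v)w_v}\,dw\Bigr|.
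\]
Integrating by parts in each variable, we find for $\sigma_0\le\sigma\le2$ and any $A$ that
\begin{equation}\label{eq:decay}
\widetilde W(s,\omega)\ll_AX^\sigma\prod_v2^{-l_v}\bigl(1+2^{-l_v}|s+i\tau_v|\bigr)^{-A}.
\end{equation}
By Fourier inversion on $\cP$,
\[
\mu(W)=\sum_{\omega\in\Omega}\frac1{2\pi i}\int_{\sigma=2}\widetilde W(s,\omega)\xi(\mu;s,\omega)\,ds.
\]
We move each integral to $\sigma=\sigma_0$. The residues add up to $\mu_0(W)$. The image of the measure $\sum_\omega dt$ under $(\omega,t)\mapsto(t+\tau_v)_v$ gives mass $O(1)$ to every unit cube in $\R^r$. Hence (3) and \eqref{eq:decay} give
\begin{equation}\label{eq:piece}
(\mu-\mu_0)(W)\ll KX^{\sigma_0}\prod_v2^{\alpha n_vl_v}\le KX^{\sigma_0}2^{m\alpha|\bl|}.
\end{equation}
Also, by \eqref{eq:decay} with $\omega=1$ and $s=\beta$,
\begin{equation}\label{eq:mass}
|\mu_0|(W[\gamma_\bl])\ll2^{-|\bl|}\sum_{\beta,\omega}|c_{\beta,\omega}|X^\beta.
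\end{equation}

Choose $J\ge1$ with $2^J\asymp T$. Since $\mu$ is positive, Lemma \ref{lem:cross} shows that
\[
|(\mu-\mu_0)(W[\chi_0])|\le\sum_{|\bl|<J}|(\mu-\mu_0)(W[\psi_\bl])|
+\sum_{|\bl|=J}(\mu+|\mu_0|)(W[\gamma_\bl]).
\]
There are $O((\log T)^r)$ terms, and \eqref{eq:piece} and \eqref{eq:mass} bound each of them as required.
\end{proof}

\section{Exponential sums}\label{sec:exp}

This section is needed only for Theorem \ref{thm:intronorm}. Throughout it $L$ is large and $t$ is real with $|t|=L^\lambda$, where $2\le\lambda\le n$.

\subsection{A bilinear estimate}
Let $\co(M)=\{a\in\co\mid\|a\|\le M\}$. Its cardinality $B$ satisfies $B\asymp M^n$. We use Vinogradov's mean value theorem over $k$.

\begin{thm}[Wooley {\cite[\S15]{Wo}}]\label{thm:vmvt}
Let $K\ge1$ and $\ell=K(K+1)/2$. The number $I$ of solutions of
\[
a_1^l+\dots+a_\ell^l=a_{\ell+1}^l+\dots+a_{2\ell}^l\qquad(1\le l\le K)
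\]
with all $a_i\in\co(M)$ is $O_{K}(B^{\ell+\eps})$.
\end{thm}

\begin{lem}\label{lem:bilinear}
Let $Q(u)=1+c_1u+c_2u^2\in k_\infty[u]$ satisfy $|c_{1,v}|+|c_{2,v}|\asymp1$ for every $v\mid\infty$. Let $\psi$ be a smooth function on $k_\infty$ whose derivatives of each order $\ge0$ are $O(1)$. Then, with $M=L^{1/3}$,
\[
\frac1{B^2}\sum_{a,b\in\co(M)}\psi(ab/L)\,|Q(ab/L)|_\infty^{-it}\ll L^{-n/(3000\lambda^2)}.
\]
\end{lem}

\begin{proof}
At each $v$ write $Q_v(u)=(1-z_1u)(1-z_2u)$ and put $s_{l,v}=z_1^l+z_2^l\in k_v$. Two consecutive power sums vanish only if $z_1=z_2=0$. So by compactness
\begin{equation}\label{eq:powersum}
|s_{l,v}|+|s_{l+1,v}|\asymp_l1.
\end{equation}
Expanding the logarithm, we have
\[
|Q(ab/L)|_\infty^{-it}=e\Bigl(\tr\sum_{l\ge1}\alpha_la^lb^l\Bigr),\qquad\alpha_l=\frac{ts_l}{2\pi lL^l}\in k_\infty.
\]
Let $K=\lfloor3\lambda\rfloor$. Consider the product of $\psi(ab/L)$ and the factor coming from $l>K$ as a function of $w=ab/M^2$. As $|t|L^{-(K+1)/3}\le1$, its derivatives are bounded on $\|w\|\le2$. We multiply it by a fixed cutoff and apply Fourier inversion. This changes only $\alpha_1$. It is therefore enough to bound
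\[
\mathcal U=\sum_{a,b\in\co(M)}e\Bigl(\tr\sum_{l=1}^K\alpha_la^lb^l\Bigr)
\]
uniformly in $\alpha_1$.

Let $\ell$ and $I$ be as in Theorem \ref{thm:vmvt}. For $\mathbf y\in\co^K$, let $\nu(\mathbf y)$ count the tuples for which the two sides of the $l$-th equation differ by $y_l$, for all $l$. Then $\sum\nu(\mathbf y)=B^{2\ell}$ and $\nu(\mathbf y)\le I$, and $\nu$ is supported on $\|y_l\|\le2\ell M^l$. Applying H\"older's inequality first in $a$ and then in $\mathbf y$, we get
\[
|\mathcal U|^{4\ell^2}\le B^{8\ell^2-4\ell}\sum_{\mathbf y}\nu(\mathbf y)
\Bigl|\sum_{a\in\co(M)}e\Bigl(\tr\sum_l\alpha_la^ly_l\Bigr)\Bigr|^{2\ell}.
\]
Take a Schwartz function $\gamma\ge0$ on $k_\infty$, with $\gamma\ge1$ on $\|y\|\le2\ell$ and with compactly supported Fourier transform. We bound $\nu(\mathbf y)$ by $I\prod_l\gamma(y_l/M^l)$ and expand the power. By Theorem \ref{thm:vmvt},
\begin{equation}\label{eq:holder}
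|\mathcal U/B^2|^{4\ell^2}\le B^{-4\ell}I^2\prod_{l=1}^KS_l\ll L^\eps\prod_{l=1}^K\frac{S_l}{M^{2nl}},
\end{equation}
where
\[
S_l=\sum_{x\in\co(2\ell M^l)}\Bigl|\sum_{y\in\co}\gamma(y/M^l)e(\tr\alpha_lxy)\Bigr|.
\]

Trivially $S_l\ll M^{2nl}$. Suppose that $3\lambda/2\le l\le5\lambda/2$, so that $3\le l\le K$. By Poisson summation, $S_l$ is $\ll M^{nl}$ times the number of pairs $(x,x')\in\co(2\ell M^l)\times\mathfrak d^{-1}$ with $\|\alpha_lx-x'\|\ll M^{-l}$. Since $\|\alpha_l\|M^l\ll L^{\lambda-2l/3}\le1$, there are $O(1)$ choices of $x'$. For each of them, $x$ lies in a box whose side at $v$ is $O(\min(M^l,|\alpha_{l,v}|^{-1}M^{-l}))$. Each of these minima is $\gg1$, and so
\[
\frac{S_l}{M^{2nl}}\ll\prod_{v\mid\infty}\min\bigl(1,|\alpha_{l,v}|^{-1}M^{-2l}\bigr)^{n_v}.
\]

The range of $l$ contains at least $\lfloor\lambda/2\rfloor\ge\lambda/4$ disjoint pairs of consecutive integers. By \eqref{eq:powersum}, for each $v$ one member of each pair satisfies $|\alpha_{l,v}|M^{2l}\gg L^{\lambda-l/3}\ge L^{\lambda/6}$. Thus \eqref{eq:holder} is $O(L^{-n\lambda^2/24+\eps})$. Finally $2\ell=K(K+1)\le21\lambda^2/2$, and $24\cdot(21/2)^2<3000$.
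\end{proof}

\subsection{Sums over cubic algebras and over ideals}

\begin{prop}\label{prop:twist}
Fix $w\in C_c^\infty(\R_+)$.
\begin{enumerate}[{\rm (1)}]
\item If $\omega\in\cl(k)^*$ and $qL^n\le Y^{1/4}$, then
\[
\sum_{R\text{ of type }j}\frac{\eta_\gq(R)\omega(D(R))}{\#\aut(R)}N(\Delta_{R/\co})^{-it}\,w\Bigl(\frac{N(\Delta_{R/\co})}Y\Bigr)
\ll Y^{1+\eps}L^{-n/(3000\lambda^2)}.
\]
\item If $\chi$ is a fixed ray class character and $L^n\le Y$, then
\[
\sum_{\mathfrak n\subset\co}\chi(\mathfrak n)N(\mathfrak n)^{-it}w(N(\mathfrak n)/Y)\ll YL^{-n/(3000\lambda^2)}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) Fix a non-zero $\Psi\ge0$ in $C_c^\infty(V_j)$, and a compact neighborhood $\mathcal K\subset V_j$ of its support. We have $N(D(g_\fin,x))=|\det g|^{-2}|P(g_\infty x)|_\infty$, and $\omega(D(g_\fin,x))$ does not depend on $x$. By \eqref{eq:unfold}, our sum is $\ll\int_{G_\A/G_k}|\Sigma(g)|\,dg$, where
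\[
\Sigma(g)=\sum_{x\in V_k}\eta_\gq(g_\fin x)\Psi_g(g_\infty x)|P(g_\infty x)|_\infty^{-it},\qquad
\Psi_g(y)=\Psi(y)\,w\Bigl(\frac{|P(y)|_\infty}{Y|\det g|^2}\Bigr).
\]
This vanishes unless $|\det g|^{-2}\asymp Y$, which we now assume. The derivatives of $\Psi_g$ are then bounded uniformly.

We claim that there is a form $z\in V_k$, a multiple of the cube of a linear form, such that
\begin{equation}\label{eq:z}
g_\fin z\in\gq V_{\ho},\qquad\|g_vz\|\asymp L^{-1}\quad(v\mid\infty).
\end{equation}
Here $\|g_vz\|$ is the largest absolute value of a coefficient. Define the height of an adelic vector as the product of its normalized maximum norms at all places. By Minkowski's theorem there is a non-zero column vector $c\in k^2$ such that $gc$ has height $O(|\det g|^{1/2})$. Let $z_0=(c_1v_1+c_2v_2)^3$. Then $gz_0$ has height
\[
h\ll|\det g|^{3/2}|\det g|^{-1}\asymp Y^{-1/4}.
\]
The $a\in k$ with $ag_\fin z_0\in\gq V_{\ho}$ form a fractional ideal $\mathfrak b$, and $N(\mathfrak b)\prod_{v\mid\infty}\|g_vz_0\|^{n_v}=qh$. By Minkowski's theorem again, some non-zero $a\in\mathfrak b$ has $\|ag_vz_0\|\ll(qh)^{1/n}$ for all $v\mid\infty$. As $|a|_\infty\ge N(\mathfrak b)$, the reverse inequalities hold too. Since $(qh)^{1/n}\ll L^{-1}$, a suitable positive integer multiple of $az_0$ satisfies \eqref{eq:z}.

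Put $\zeta=Lg_\infty z$ and $M=L^{1/3}$. The function $\eta_\gq$ is periodic modulo $\gq V_{\ho}$. We replace $x$ by $x+abz$ and average over $a,b\in\co(M)$. With $y=g_\infty x$ this gives
\[
|\Sigma(g)|\le\sum_{x\in V_k}\eta_\gq(g_\fin x)
\Bigl|\frac1{B^2}\sum_{a,b\in\co(M)}\Psi_g\Bigl(y+\frac{ab}L\zeta\Bigr)\Bigl|P\Bigl(y+\frac{ab}L\zeta\Bigr)\Bigr|_\infty^{-it}\Bigr|.
\]
The inner sum vanishes unless $y\in\mathcal K$, because $\|ab/L\|\le L^{-1/3}$.

For $y\in\mathcal K$ put $Q(u)=P(y+u\zeta)/P(y)$. At each $v$ this polynomial has degree one or two. To see this we may assume $\zeta_v=v_2^3$. The coefficient of $u^2$ in $P(y+uv_2^3)$ is $-27y_0^2$. If $y_0=0$, the coefficient of $u$ is $-4y_1^3$, which is non-zero as $P(y)\ne0$. The pair $(y,\zeta)$ ranges over a compact set of such pairs, so Lemma \ref{lem:bilinear} applies uniformly. Hence
\[
\Sigma(g)\ll L^{-n/(3000\lambda^2)}\sum_{x\in V_k}\eta_\gq(g_\fin x)\one_{\mathcal K}(g_\infty x).
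\]
Every non-zero term has $N(D(g_\fin,x))\asymp Y$. We integrate over $g$ and use \eqref{eq:unfold} and Lemma \ref{lem:abs}. This proves (1).

(2) It is enough to sum over one narrow ray class. Its ideals are $x\mathfrak c^{-1}$ for a fixed $\mathfrak c$, where $x$ runs over the totally positive elements of a coset $x_*+\mathfrak b$ of a fixed ideal, modulo a subgroup of finite index in $\co^\times$. A smooth partition of unity for this subgroup turns the sum into
\[
\sum_{x\in x_*+\mathfrak b}\Psi(x/Y^{1/n})|x|_\infty^{-it},
\]
up to a factor of modulus one, with a fixed $\Psi\in C_c^\infty(k_\infty^\times)$. Choose a rational integer $z\in\mathfrak b$ with $z\asymp Y^{1/n}/L$, and shift $x$ by $abz$ as before. There are $O(Y)$ relevant $x$. For each of them Lemma \ref{lem:bilinear} applies with $Q(u)=1+(Lz/x)u$.
\end{proof}

\section{Density theorems}\label{sec:density}

We put $\mu^{\rm irr}=\mu^{\max}-\frac12\mu^{\rm red}$. Apart from the single algebra $k^3$, this measure counts the non-cyclic cubic fields of type $j$ with weight $1$ and the cyclic ones with weight $1/3$. There are $O(X^{1/2+\eps})$ cyclic fields with $N(\Delta_{F/k})\le X$, by the bound used in Lemma \ref{lem:abs}. So it suffices to prove both theorems for $\mu^{\rm irr}$. By Propositions \ref{prop:max} and \ref{prop:red}, the residues of $\xi(\mu^{\rm irr};s,\omega)$ at $1$ and $5/6$ are
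\begin{equation}\label{eq:res}
\delta(\omega)\frac{\gA_j}{\zeta_k(3)}\quad\text{and}\quad
\frac56\,\delta(\omega^3)\frac{\gB_jL(1/3,\omega^{-1})}{\zeta_k(2)L(5/3,\omega)}.
\end{equation}

\subsection{Ordering by the house}

\begin{thm}\label{thm:house}
For any number field $k$ and any $\eps>0$,
\[
\#\{F\in\cF(j,\ga)\mid H(F)\le X\}
=\kappa_\ga(1)A_jX+\kappa_\ga(5/6)B_j(\ga)X^{5/6}+O(X^{\theta+\eps}).
\]
\end{thm}

\begin{proof}
We may assume that $\theta+2\eps\le5/6$. Let $E_\bq$ be the difference between $\mu_\bq\{D\in\cP_\ga\mid H(D)\le X\}$ and the main term in Theorem \ref{thm:tauber}, and put $Y=X/f^2$. We claim that
\begin{equation}\label{eq:Eq}
E_\bq\ll q^{1+2\eps}(Y/q)^{\theta+2\eps}.
\end{equation}

Suppose first that $Y\ge q$. By \eqref{eq:xiq} and Proposition \ref{prop:convex}, Theorem \ref{thm:tauber} applies with $\sigma_0=\eps$, $\alpha=2$ and $K\ll qf^{-2\eps}$. With the bound for the residues in Proposition \ref{prop:max}, it gives
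\[
E_\bq\ll(\log T)^r\bigl(q^\eps Y/T+qY^\eps T^{2m}\bigr).
\]
The choice $T=2(Y/q)^{1/(2m+1)}$ yields \eqref{eq:Eq}. If $Y<q$, we bound the count and the main term separately. Since $H\ge N$, \eqref{eq:trivial} and Proposition \ref{prop:max} give $E_\bq\ll q^\eps(Y^{1+\eps}+Y^{5/6})$. This again implies \eqref{eq:Eq}.

Now sum over $\bq$. With $q_i=N(\gq_i)$, and since $\theta\ge2/3$,
\[
\sum_\bq|E_\bq|\ll X^{\theta+2\eps}\sum_\bq q_1^{1-3\theta-4\eps}q_2^{1-5\theta}q_3^{-4\theta}\ll X^{\theta+2\eps}.
\]
By Propositions \ref{prop:sieve} and \ref{prop:max}, the asymptotic formula of Theorem \ref{thm:tauber} therefore holds for $\mu^{\max}$ with error $O(X^{\theta+2\eps})$.

For $\mu^{\rm red}$ we apply Theorem \ref{thm:tauber} directly. By Proposition \ref{prop:red} we may take $\sigma_0=1/2+\eps$, $\alpha=1/4$ and $K\ll1$. With $T=X^{1/3}$ the error is $O(X^{2/3+2\eps})$. We subtract and insert the residues \eqref{eq:res}.
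\end{proof}

\begin{rem}
Take finitely many $D_i\in\cP^1$ and put $H'(D)=\min_iH(DD_i)$. The proof of Lemma \ref{lem:boxes} works for $H'$, with $\mathcal M$ replaced by a finite union of translates of such sets. So Theorem \ref{thm:house} holds for $H'$, with $\kappa_\ga$ defined by $H'$. The function $H$ is continuous on $\cP^1$ and has minimum $1$. Hence for any $\eps>0$ we can arrange that $N\le H'\le(1+\eps)N$. The implied constant depends on the $D_i$, so this does not give the secondary term for $N$ itself.
\end{rem}

\subsection{Ordering by the norm}

\begin{thm}\label{thm:norm}
For any number field $k$ of degree $n$,
\[
\#\{F\in\cF(j,\ga)\mid N(\Delta_{F/k})\le X\}=A_jX+O\bigl(X^{1-n^{-2/3}/120}\bigr).
\]
\end{thm}

\begin{proof}
Put $\vartheta=n^{-2/3}/116$. Fix $w\in C_c^\infty(\R_+)$ with $w=1$ on $[1/2,4]$. We first show that, uniformly for $|t|\le X^\vartheta$,
\begin{equation}\label{eq:twisted}
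\int_{\cP_\ga}N^{-it}w(N/X)\,d\mu^{\rm irr}=A_j\int_0^\infty u^{-it}w(u/X)\,du+O(X^{1-\vartheta+\eps}).
\end{equation}
We detect the component $\cP_\ga$ by the characters $\omega\in\cl(k)^*$. For these $C(s,\omega)=(1+|s|)^n$.

If $|t|\le X^{1/(4n)}$, we apply Mellin inversion and move the contour to $\sigma=7/8$. The pole at $1$ gives the main term, by \eqref{eq:res}. By Propositions \ref{prop:max} and \ref{prop:red}, the remainder is
\[
\ll X^{7/8}(1+|t|)^{n/4+\eps}\ll X^{15/16+\eps}.
\]

Now let $X^{1/(4n)}<|t|\le X^\vartheta$. The integral on the right of \eqref{eq:twisted} is $O(1)$, by repeated integration by parts. Put $L=X^{1/(8n)}$. Then $|t|=L^\lambda$ with $2\le\lambda\le8n\vartheta\le n$. As $116^3>8^3\cdot3000$, we have
\[
L^{-n/(3000\lambda^2)}\le X^{-1/(8^3\cdot3000\,n^2\vartheta^2)}\le X^{-\vartheta}.
\]
We expand $\mu^{\max}$ by Proposition \ref{prop:sieve}. By \eqref{eq:trivial}, the terms with $f>X^\vartheta$ contribute $O(X^{1-\vartheta+\eps})$. If $f\le X^\vartheta$ and $Y=X/f^2$, then
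\[
qL^n\le X^{\vartheta+1/8}\le X^{1/4-\vartheta/2}\le Y^{1/4}.
\]
So Proposition \ref{prop:twist} (1) bounds the term by $Y^{1+\eps}X^{-\vartheta}$. The sum of these bounds is $O(X^{1-\vartheta+\eps})$.

For $\mu^{\rm red}$ we use Proposition \ref{prop:red}. The characters $\chi$ now have finite order. We expand $1/L^S(2s,\chi^2)$ as a sum over ideals $\gf$. We bound the terms with $f>X^\vartheta$ trivially, and the others by Proposition \ref{prop:twist} (2) with $Y\asymp X/f^2$. The total is again $O(X^{1-\vartheta+\eps})$. This proves \eqref{eq:twisted}.

Let $T=X^{\vartheta-\eps}$. Take smooth functions $\psi_-\le\one_{(1,2]}\le\psi_+$ that differ from $\one_{(1,2]}$ only within $1/T$ of the endpoints, and whose $l$-th derivatives are $O(T^l)$. For large $X$ we have
\[
\psi_\pm(u)=w(u)\int_\R\widetilde\psi_\pm(t)u^{-it}\,dt,\qquad
\widetilde\psi_\pm(t)\ll_A(1+|t|)^{-1}(1+|t|/T)^{-A}.
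\]
The range $|t|>X^\vartheta$ is negligible, so \eqref{eq:twisted} gives
\[
\int_{\cP_\ga}\psi_\pm(N/X)\,d\mu^{\rm irr}=A_jX+O(X^{1-\vartheta+2\eps}).
\]
The measure $\mu^{\rm irr}$ is positive on $\{N>1\}$. Hence the same formula holds for $\mu^{\rm irr}\{D\in\cP_\ga\mid X<N(D)\le2X\}$. Summing over dyadic intervals and taking $\eps$ small completes the proof.
\end{proof}

\end{document}
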